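\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\newterm}{\textsf}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bR}{\mathbf R}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\nul}{null}

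\begin{document}
\title[Dehn functions via bounded $K$-theory]{Dehn Functions of Universal Lattices via $K$-Theory with Polynomial Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a polynomial ring over $\Z$, over $\Z[1/m]$, or over a finite field. We prove that $\SL_n(R)$ satisfies a polynomial isoperimetric inequality for $n\geq \dim R+3$. This applies to $\SL_n(\Z[t])$ for $n\geq5$ and to $\SL_n(\F_q[t])$ for $n\geq 4$. As a consequence, every finitely generated linear group embeds in a finitely presented group which has polynomial Dehn function and is linear over the same field. The proof establishes homotopy invariance and injective stability for $K_2$ with polynomial bounds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Dehn function of a finitely presented group records how many defining relations are needed to prove that a word of length $\ell$ is trivial. It is both a measure of the complexity of the word problem and an invariant of large scale geometry.

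For arithmetic groups a great deal is known. Young proved that $\SL_n(\Z)$ has quadratic Dehn function for $n\geq5$ \cite{You}, and Leuzinger--Young determined the filling functions of nonuniform arithmetic lattices in higher rank Lie groups \cite{LY}. Bestvina--Eskin--Wortman obtained polynomial bounds for $S$-arithmetic groups in any characteristic when $S$ has at least three places \cite{BEW}. In each case the group is a lattice acting on a nonpositively curved space. One fills a loop in that space and pushes the filling out of the cusps.

The groups $\SL_n(\Z[t_1,\dots,t_d])$, called universal lattices after Shalom \cite{Sha}, do not come with such a description, since the ring has Krull dimension at least two. Their finite presentability for large $n$ is instead a theorem of algebraic $K$-theory. Steinberg groups are finitely presented \cite{RS,KM}, $K_2$ is stable \cite{vdK1,ST}, and $K_2$ is homotopy invariant \cite{Qui}. The last two results give no useful bound on areas. Quillen's theorem replaces a relation of length $\ell$ by relations among matrices whose rank grows with $\ell$, and stability then lowers the rank one step at a time, with a loss at every step. We show that both can be carried out at polynomial cost.

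\begin{theorem}\label{main1}
Let $\Lambda$ be a finite field or $\Z[1/m]$ with $m\geq1$, and let $R=\Lambda[t_1,\dots,t_d]$ with $d\geq1$. For $n\geq\dim R+3$, the group $\SL_n(R)$ is finitely presented and its Dehn function is bounded by a polynomial.
\end{theorem}

We know of no earlier polynomial bound for a ring of dimension at least two. The case $R=\F_q[t]$ is predicted by the conjecture of \cite{BEW} but is not covered by their theorem. There the range $n\geq4$ is sharp, as $\SL_3(\F_q[t])$ is not finitely presented \cite{Beh}. We do not determine the degree of the polynomial, and we do not claim that the range of $n$ is optimal in general.

Birget--Ol'shanskii--Rips--Sapir proved that a finitely generated group has word problem in NP if and only if it embeds in a finitely presented group with polynomial Dehn function \cite{BORS}. Their theorem applies to linear groups \cite{LZ,Sim}, but the larger group is built from a machine and carries no given linear representation. Theorem~\ref{main1} lets us stay among linear groups.

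\begin{theorem}\label{main2}
Let $K$ be a field. Every finitely generated subgroup of $\GL_r(K)$ embeds, for some $n$, in a finitely presented subgroup of $\SL_n(K)$ whose Dehn function is bounded by a polynomial.
\end{theorem}

\begin{example}
Baumslag's metabelian group is a subgroup of $\GL_2(A)$ with $A=\Z[u,u^{-1},(1+u)^{-1}]$, and its Dehn function is exponential \cite{KR}. Since $A=\Z[t][u]/(u(1+u)(t-u)-1)$ is free of rank $3$ over $\Z[t]$, the group embeds in $\GL_6(\Z[t])\subset\SL_7(\Z[t])$. The latter has polynomial Dehn function.
\end{example}

Our proof borrows several devices. Short words for large elementary matrices are used in \cite{LMR,You}. Proving uniform bounds by working with a ring of families follows van den Dries--Schmidt \cite{DS}, and $K$-theory of product categories, without bounds, was studied by Carlsson \cite{Car}. Our homotopy invariance follows the outline of \cite[\S6]{Qui}. Spaces of frames are the standard tool for stability \cite{vdK2,Sus2}. What has to be added is a d\'evissage for filtrations of unbounded length, and a contraction of the space of frames which lowers the rank all at once.

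\subsection{Outline}
In \S\ref{sec:algebra} we set up polynomially bounded families and collect the effective commutative algebra we need. In \S\ref{sec:words} we introduce short derivations in Steinberg groups and show that they have polynomial area in a finite presentation. In \S\ref{sec:stable} we give every relation in $\SL_n(R)$ a short derivation from a relation over $\Lambda$, using polynomially many additional indices. These indices are removed in \S\ref{sec:stability}. Theorems~\ref{main1} and~\ref{main2} are proved in \S\ref{sec:main}.

\subsection{Notation and conventions}
\begin{itemize}
\item $\Lambda$ and $R$ are as in Theorem~\ref{main1}, $D=\dim R$, and $n\geq D+3$ is fixed. Thus $n\geq4$, and $n\geq5$ in characteristic zero.
\item $[a,b]=aba^{-1}b^{-1}$. The \newterm{area} of a relation in a presentation is the least number of conjugates of relators and their inverses of which it is the product.
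\item For a ring $A$ and a set of indices $Z$, the Steinberg group $\St_Z(A)$ has letters $x_{ij}(a)$, with $i\neq j$ in $Z$ and $a\in A$, and relators
\begin{align*}
&x_{ij}(a)x_{ij}(b)x_{ij}(a+b)^{-1},\\
&[x_{ij}(a),x_{kl}(b)] && (j\neq k,\ i\neq l),\\
&[x_{ij}(a),x_{jk}(b)]\,x_{ik}(ab)^{-1} && (i\neq k).
\end{align*}
We call $a$ the \newterm{entry} and $j$ the \newterm{column index} of $x_{ij}(a)$.
\item $\pi(w)$ is the product of elementary matrices given by a word $w$. For a word over $R$, we obtain $w(0)$ by setting $t_1=\dots=t_d=0$.
\item We use Quillen's additivity, resolution and localization theorems \cite[\S\S3--5]{Qui}. We also use that $K$-theory commutes with filtered unions, and that $K_1$ and $K_2$ are unchanged by idempotent completion.
\end{itemize}

\section{Polynomial Bounds in Commutative Algebra}\label{sec:algebra}

This section fixes the language in which all estimates are made. We then show that linear equations can be solved, and prime ideals avoided, within polynomial bounds.

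\subsection{Small Families}
Let $S$ be one of $\Lambda$, $R$, $R[z]$. As ring generators of $S$ we take its variables and one generator of $\Lambda$.

\begin{definition}
The \newterm{size} of $a\in S$ is the least $s\geq2$ such that $a$ is an integer polynomial in the generators, of degree at most $s$, whose coefficients have absolute values summing to at most $2^s$.

Let $I$ be a set with a function $L:I\to[2,\infty)$. A family of numbers indexed by $I$ is \newterm{small} if it is bounded in absolute value by $L^C$ for a constant $C$. It is \newterm{bounded}, or $O(1)$, if it is bounded by a constant. A family of elements is small if their sizes are. A family of matrices is small if their dimensions and entries are.
\end{definition}

Everything below depends on an index in $I$, which we suppress. In the application $I$ is the set of all relations in $\SL_n(R)$, and $L$ is the length plus two. When we attach an object to each member of some further set, such as the vertices of a grid, we enlarge $I$ accordingly. The constants are therefore uniform over that set too.

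Sums and products of a small number of small matrices are small, and so are their minors. In particular, the small families of elements of $R$ form a ring, which we denote by $\bR$.

\begin{proposition}[Aschenbrenner]\label{linear}
Let $A$ be a small matrix over $S$. Then $\ker A$ is generated by the columns of a small matrix. If $b$ is small and $Ay=b$ is solvable, then it has a small solution.
\end{proposition}

\begin{proof}
Adjoining columns for the defining relations of $S$, we may work over a polynomial ring over $\Z$ in a fixed number of variables. By \cite[Theorems 4.1 and 6.1]{Asc}, there are generators of the kernel, and a solution, of degree polynomial in the number of rows, the degree and the logarithmic height of the system. Comparing coefficients up to that degree gives a small system of linear equations over $\Z$. By Hermite normal form, it has a small solution and its kernel has a small basis.
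\end{proof}

\subsection{Avoiding Prime Ideals}

\begin{lemma}\label{count}
An ideal $\mathfrak a\subset R$ generated by elements of size at most $s$ has at most $s^{\kappa}$ minimal primes, where $\kappa$ depends only on $R$.
\end{lemma}

\begin{proof}
Over a field, B\'ezout's inequality gives the bound $s^d$ \cite{Hei}. So let $\Lambda=\Z[1/m]$. The reduced Gr\"obner basis of $\mathfrak a\otimes\Q$ has degree $s^{O(1)}$ \cite{Dub}, and hence has $s^{O(1)}$ elements. Each is a combination of the generators with multipliers of degree $s^{O(1)}$ \cite{Her}. By Cramer's rule there is a positive integer $\Delta$ with $\log\Delta=s^{O(1)}$ such that $\mathfrak a[1/\Delta]$ contains monic polynomials with the same leading monomials.

Then $(R/\mathfrak a)[1/\Delta]$ is free over $\Lambda[1/\Delta]$ on the standard monomials. Every minimal prime of $\mathfrak a$ therefore lies over $0$ or over a prime factor of $\Delta$. Each of these fibers contributes at most $s^d$ of them.
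\end{proof}

For an integer $T\geq2$, let $J_T$ be the intersection of the maximal ideals of $R$ whose residue field has at most $T$ elements. We call a prime $\p$ \newterm{$T$-large} if $|R/\p|>T$. All other primes are among these maximal ideals. As in the sieve of \cite{Poo}, we prescribe values at the small residue fields and choose at random elsewhere.

\begin{lemma}\label{avoid}
There is a constant $\kappa$, depending only on $R$, with the following property. Suppose we are given fewer than $T^c$ pairs $(\p,W)$, where $\p$ is a $T$-large prime and $W\subset k(\p)^N$ is an affine subspace of codimension at least $c$. Then every class in $(R/J_T)^N$ has a lift to $R^N$ whose entries have size at most $T^\kappa$ and which lies in none of the $W$.
\end{lemma}

\begin{proof}
There are $T^{O(1)}$ homomorphisms from $R$ to fields with at most $T$ elements, so $\Theta=|R/J_T|$ satisfies $\log\Theta=T^{O(1)}$. The subgroups of $R/J_T$ spanned by monomials of degree at most $j$ in the ring generators increase strictly until they exhaust it. This happens for some $j\leq\log_2\Theta$, so every class has a representative of size $T^{O(1)}$. The ideal $J_T$ is generated by the integer polynomials of degree at most $j+1$ which vanish in $R/J_T$. These form a lattice containing $\Theta$ times every monomial. Hence $J_T$ has $T^{O(1)}$ generators $h_b$ of size $T^{O(1)}$.

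Let $\theta$ be a random polynomial of degree at most $T$ in $t_1,\dots,t_d$, with independent coefficients uniform in $\Lambda$ if $\Lambda$ is finite, and in $\{0,\dots,T!-1\}$ otherwise. We claim that modulo a $T$-large prime $\p$, each value of $\theta$ has probability at most $1/T$. If $\Lambda$ is infinite and $R/\p$ has characteristic $0$ or greater than $T$, the constant term ensures this. In the remaining cases $\theta$ is uniform on the span of the monomials of degree at most $T$ over the finite image of $\Lambda$. This span is all of $R/\p$ or has dimension greater than $T$.

Now take each entry of the lift to be a representative plus $\sum_bh_b\theta_b$, using independent copies of $\theta$ throughout. Some $h_b$ is nonzero modulo $\p$. On $W$, some $c$ coordinates are determined by the others. So the lift lies in $W$ with probability at most $T^{-c}$, and the lemma follows.
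\end{proof}

\begin{corollary}\label{sr}
The ring $\bR$ has stable rank at most $D+1$.
\end{corollary}

\begin{proof}
Let $(a_0,\dots,a_D,b)$ be a small unimodular row. We choose small $r_0,\dots,r_D$ in turn so that $a_j'=a_j+r_jb$ avoids those minimal primes of $(a'_0,\dots,a'_{j-1})$ which do not contain $b$. Each such prime excludes one value of $r_j$, and their number is small by Lemma~\ref{count}. So $r_j$ is provided by Lemma~\ref{avoid}, with $c=1$, with $T$ exceeding that number, and with suitable residues modulo $J_T$.

By induction, a prime containing $a'_0,\dots,a'_j$ but not $b$ has height greater than $j$. A prime containing $b$ and all the $a'_j$ would contain all the $a_j$. Hence $(a_0',\dots,a_D')$ is unimodular over $R$, and so over $\bR$ by Proposition~\ref{linear}.
\end{proof}

\section{Short Derivations in Steinberg Groups}\label{sec:words}

It is convenient to work with all the Steinberg relators, counting each at unit cost. In this section we describe the resulting calculus, and then compare it with area in a finite presentation.

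\subsection{Derivations and Grids}

\begin{definition}
A word over $R$ is \newterm{short} if its length and entries are small. A \newterm{step} inserts or deletes a Steinberg relator, or a letter next to its inverse. We write $w\approx w'$ if one short word is obtained from the other by a small number of steps with small entries. We add ``in $\St_Z$'' if only indices in $Z$ are used.
\end{definition}

\begin{remark}\label{transfer}
Words and derivations of bounded length on a fixed finite set of indices have finitely many shapes. After splitting $I$ into finitely many parts, families of them with small entries are the same as single words and derivations over $\bR$. In particular, an identity in $\St_r(\bR)$ yields derivations with $O(1)$ steps.
\end{remark}

If all column indices of a word $w$ lie in $Z$, its \newterm{truncation} $w_Z$ is obtained by deleting the letters $x_{ij}(a)^{\pm1}$ with $i\notin Z$. The columns of $\pi(w)$ outside $Z$ are those of the identity, and $\pi(w_Z)$ is its principal submatrix on $Z$.

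\begin{lemma}\label{calculus}
Let $u$ and $w$ be short words with $\pi(w)=1$.
\begin{enumerate}
\item We have $uw\approx wu$, using one additional index. Hence a commutator of short words depends, up to $\approx$, only on their matrices.
\item An even permutation $\sigma$ of a small set of indices is the matrix of a short word $\tilde\sigma$ in those indices, and $\tilde\sigma u\tilde\sigma^{-1}\approx\sigma(u)$, where $\sigma$ acts by renaming indices.
\item If the column indices of $w$ lie in $Z$ and $Z\subset Z'$, then $w_{Z'}\approx w_Z$ in $\St_{Z'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we follow \cite[Theorem 5.1]{Mil}. Let $0$ be a new index. Conjugating $x_{i0}(a)$ by $w$, one letter at a time, gives products $\prod_jx_{j0}(a_j)$ whose entries are read off from partial products of $\pi(w)$. So $w$ commutes with $x_{i0}(a)$ up to $\approx$. The same holds for $x_{0j}(1)$, and hence for $x_{ij}(a)\approx[x_{i0}(a),x_{0j}(1)]$.

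For (2), write $\sigma$ as a product of a small number of $3$-cycles. For one $3$-cycle and one letter, the claim is a specialization of one of finitely many identities over $\Z[a]$ \cite[\S9]{Mil}.

For (3), the letters $x_{ij}(a)$ with $i\in Z'\setminus Z$ and $j\in Z$ commute with each other and are normalized by $\St_Z$. Carry them to the right end of $w_{Z'}$, combining like letters on the way. The entries which occur are entries of partial products of $\pi(w)$, and at the end they are all zero.
\end{proof}

\begin{lemma}\label{grid}
Suppose $w\approx1$ in $\St_Z$. There are a rectangular grid $Q\subset\Z^2$ with small sides, small matrices $g_v$ at its vertices, and words $x_e$ of bounded length with small entries on its oriented edges $e:v\to v'$, all with indices in $Z$, such that $g_{v'}=g_v\pi(x_e)$ and:
\begin{enumerate}
\item the word around each unit square is reduced to $1$ in $O(1)$ steps;
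\item the boundary of $Q$ reads $w$, and each vertex within distance one of the boundary carries the matrix of a prefix of $w$;
\item the matrices at the corners of each unit square agree outside two columns, and lie in one coset $gU$, where $U$ is the unitriangular group for some ordering of the indices.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the successive words of a derivation as rows, padded by blanks to a common small length. Insert further rows in which a blank moves past one letter. We can arrange in this way that consecutive rows differ only in a window of bounded length, which contains the letters of one step or a single letter.

Label each vertex by the matrix of the prefix ending there. Label a vertical edge inside the window by $\alpha^{-1}\beta$, where $\alpha,\beta$ are the parts of the two windows to its left. Give the other vertical edges the empty word. Finally, repeat the first and last row and column. Property (3) holds because the letters of a relator have at most two column indices and lie in a common unitriangular group.
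\end{proof}

\subsection{From Derivations to Area}
We write $R$ as a quotient of $\Z[Y]$, where $Y$ consists of $t_1,\dots,t_d$ and the following variables. If $\Lambda=\F_q$, take $y$ mapping to a generator of $\F_q$. If $\Lambda=\Z$, take $y\mapsto2$. If $\Lambda=\Z[1/m]$ with $m\geq2$, take $y\mapsto m$ and $y'\mapsto1/m$. An element of $\Z[Y]$ is \newterm{sparse} if it is a signed sum of a small number of monomials of small degree.

\begin{lemma}\label{sparse}
Every small element of $R$ has a sparse lift. There are finitely many $r_b$ in the kernel of $\Z[Y]\to R$ such that every sparse element of the kernel is $\sum r_bf_b$ with $f_b$ sparse.
\end{lemma}

\begin{proof}
The first claim is clear over $\F_q$, and follows from expansion in base $2$ or $m$ otherwise. For the second claim over $\F_q$, use $y^q-y$ to lower the degree in $y$ below $q$. Then use a basis of the lattice of integer polynomials of degree less than $q$ which vanish in $\F_q$.

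Over $\Z[1/m]$, use $yy'-1$ to pass to Laurent polynomials in $y$. Reducing a monomial in this way takes a sparse multiplier. If $f=(y-m)g$, the sums of absolute values of the coefficients satisfy $(m-1)\|g\|_1\leq\|f\|_1$, so $g$ is sparse when $f$ is. The same estimate applies to $y-2$ over $\Z$.
\end{proof}

Recall that $\St_n(A)$ is finitely presented when $n\geq4$ and $A$ is a finitely generated commutative ring \cite{RS,KM}. Let $\Sigma$ be the set of letters with entries in $\{1\}\cup Y$. It generates $\St_n(\Z[Y])$ and $\St_n(R)$. We fix a finite presentation of $\St_n(R)$ on $\Sigma$.

\begin{proposition}\label{area}
If $w$ is a word in $\Sigma$ and $w\approx1$ in $\St_n$, then $w$ has small area.
\end{proposition}

\begin{proof}
By a \newterm{monomial relator} we mean one of the two commutator relators with monomials $\mu,\nu$ in place of $a,b$. Define $x_{ij}(f)$, for a signed sum $f$ of monomials, as the corresponding product of letters. Collecting terms expresses each Steinberg relator for such sums through monomial relators, whose number is polynomial in the number of terms. In particular, the monomial relators present the Steinberg group of a polynomial ring over $\Z$.

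Let $B=\Z[Y,z_1,z_2]$. Since $\St_n(B)$ is finitely presented, there is $c$ with the following property: every relation among letters whose entries are monomials of degree at most $|Y|+2$ follows from monomial relators with entries of degree at most $c$. Put $M=2c$. Each monomial in $Y$ is uniquely $\mu=\mu_1^M\mu_0$, where all exponents of $\mu_0$ are less than $M$. For each $\mu_0$ fix a word $W_{ij,\mu_0}(z)$, with entries in $\{1,z\}\cup Y$, which equals $x_{ij}(z^M\mu_0)$ in $\St_n(\Z[Y,z])$.

We define words $X_{ij}(\mu)$ in $\Sigma$. For $\deg\mu\leq1$ take the letter $x_{ij}(\mu)$. Otherwise take $W_{ij,\mu_0}(z)$ and replace each $x_{kl}(z)$ by $X_{kl}(\mu_1)$. Let $a(s)$ be the largest area of a monomial relator with $\deg\mu,\deg\nu\leq s$, written in the words $X_{ij}$. We claim that
\begin{equation}\label{recursion}
a(s)\leq C\,a(s/2)+C\qquad(s\geq M).
\end{equation}

Write $\mu_0\nu_0=\eta^M\lambda_0$ as above, so that $\eta$ is squarefree and $\mu\nu=(\mu_1\nu_1\eta)^M\lambda_0$. In the relator, replace the letters with entries $\mu$, $\nu$ and $\mu\nu$ by the words
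\[
W_{\mu_0}(z_1),\qquad W_{\nu_0}(z_2),\qquad W_{\lambda_0}(z_1z_2\eta)
\]
with the same indices. The result is a relation in $\St_n(B)$, and it belongs to a fixed finite list. So it is a product of boundedly many conjugates of monomial relators with entries of degree at most $c$.

Now substitute $x_{kl}(\xi)\mapsto X_{kl}(\xi|_{z_1=\mu_1,z_2=\nu_1})$. Those relators become monomial relators of degree at most $cs/M=s/2$. The relation becomes the relator we started from, up to finitely many corrections for entries of degree at most one. This proves \eqref{recursion}, so $a(s)$ is polynomially bounded.

Hence the words $X_{ij}(f)$, for sparse $f$, satisfy the Steinberg relations with small area. If $f=\sum r_bf_b$ is as in Lemma~\ref{sparse}, then $X_{ij}(f)$ is within small area of $\prod_b[X_{ik}(r_b),X_{kj}(f_b)]$, which has bounded area. So if we replace each $x_{ij}(a)$ by $X_{ij}$ of a sparse lift of $a$, then every Steinberg relator over $R$ with small entries acquires small area. Apply this replacement to a short derivation of $w$.
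\end{proof}

\section{Homotopy Invariance with Polynomial Bounds}\label{sec:stable}

We now show that $w\approx w(0)$ for every short relation $w$. Families of modules of small size form an abelian category, to which Quillen's general theorems apply. His arguments by finite filtrations do not carry over, since the filtrations now have unbounded length. However, we can form the direct sum of all the terms of such a filtration. If $0=F_0\subset\dots\subset F_T=M$ with $T$ small, there is one exact sequence
\begin{equation}\label{telescope}
0\to\bigoplus_{j<T}F_j\to M\oplus\bigoplus_{j<T}F_j\to\bigoplus_{j\leq T}F_j/F_{j-1}\to0 .
\end{equation}
It shows that $M$ and its associated graded have the same class in $K_0$. If the $F_j$ and their quotients are exact functors of $M$, additivity gives the same conclusion in all degrees.

\subsection{Categories of Small Modules}

\begin{definition}
Let $S$ be $\Lambda$, $R$ or $R[z]$. The objects of $\cM(S)$ are families of $S$-modules presented by small matrices. Its morphisms are the families of homomorphisms induced by small matrices. The full subcategory $\cP(S)$ consists of the families of free modules of small rank.

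Grade $S$ by giving $t_1,\dots,t_d,z$ degree one. The categories $\cM^{\gr}(S)$ and $\cP^{\gr}(S)$ are defined in the same way, using homogeneous matrices and generators of small degrees.
\end{definition}

By Proposition~\ref{linear}, termwise kernels and cokernels of morphisms have small presentations, factorizations through them are small, and a termwise isomorphism has a small inverse. So $\cM(S)$ is abelian, exactness is checked termwise, and the objects of $\cP(S)$ are projective.

Since $S$ has finite global dimension, a fixed syzygy of any object is termwise projective. A splitting of its presentation solves a small linear system, so it can be chosen small. The resolution theorem now gives
\[
K_q(\cP(S))\cong K_q(\cM(S))\qquad(q=1,2).
\]
Taking homogeneous components, all of this holds for the graded categories as well.

\begin{lemma}\label{graded}
Let $q\in\{1,2\}$. The functor $S\otimes_\Lambda-$ induces an isomorphism $K_q(\cP^{\gr}(\Lambda))\to K_q(\cM^{\gr}(S))$. If $\tau$ denotes the functor raising degrees by one, then $1-\tau$ is injective on $K_q(\cP^{\gr}(\Lambda))$.
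\end{lemma}

\begin{proof}
Each class in $K_q(\cP^{\gr}(S))$ comes from the subcategory with generators in degrees $[-B,B]$, for some small $B$. On it, filter $P$ by the submodules generated in degrees at most $j$. These are exact functors, and the associated graded is $S\otimes_\Lambda(P/S_{>0}P)$. By \eqref{telescope}, the functor $P\mapsto P/S_{>0}P$ induces an inverse to $S\otimes_\Lambda-$.

Next let $\xi=\tau\xi$, with $\xi$ supported in degrees $[-B,B]$. Applying the exact functor $\bigoplus_{j=0}^{2B}\tau^j$ and cancelling gives $\xi=\tau^{2B+1}\xi$. Projection to degrees at most $B$ fixes the left side and kills the right side. Hence $\xi=0$.
\end{proof}

\subsection{D\'evissage}
Let $S=R[z]$. For small $T$, let $\cT_T\subset\cM^{\gr}(S)$ consist of the modules killed by $z^T$, and let $\cT$ be the union of these categories. Note that $\cT_1=\cM^{\gr}(R)$. The next proof uses modules over the Auslander algebra of $S/z^T$, which also appears in \cite{KL}.

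\begin{proposition}\label{devissage}
The map $K_1(\cT_1)\to K_1(\cT)$ is surjective.
\end{proposition}

\begin{proof}
It suffices to treat $\cT_T$. Let $\cC$ be the abelian category of diagrams
\[
0=M_0\rightleftarrows M_1\rightleftarrows\dots\rightleftarrows M_T
\]
of graded $S$-modules, with all modules and maps small. Here the maps $u:M_{j-1}\to M_j$ have degree $0$, the maps $v:M_j\to M_{j-1}$ have degree $1$, and both composites equal $z$. Then $z^jM_j=0$.

The exact functor $e:\cC\to\cT_T$, $M\mapsto M_T$, has a fully faithful right adjoint $\rho$. It sends $N$ to the diagram $(\ker z^j|_N)_j$, with $u$ the inclusion and $v=z$. So $\cT_T$ is the quotient of $\cC$ by $\cC_0=\ker e$ \cite[III.2]{Gab}, and there is an exact sequence
\[
K_1(\cC)\xrightarrow{\ e\ }K_1(\cT_T)\to K_0(\cC_0)\to K_0(\cC).
\]

We claim that the last map is injective. On an object $M$ of $\cC_0$, the operators $u,v$ commute and $(u,v)^{2T}M=0$. Applying \eqref{telescope} to the filtration by $(u,v)^jM$ shows that $K_0(\cC_0)$ is generated by objects with $u=v=0$. Define an exact functor $\cC\to\cC_0$ by discarding $M_T$, restricting the other terms to $R$, and letting $u,v,z$ act by zero. The restricted modules are small because $S/z^T$ is free over $R$ of small rank. This functor fixes the generators just described, which proves the claim. Hence $e$ is surjective on $K_1$.

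Let $\cC'\subset\cC$ consist of the diagrams in which all $u$ are injective. It is closed under subobjects and extensions. An element $a\in M_j$ defines a map to $M$ from a shift of $\rho(S/z^j)$, which sends the generators of its terms to $v^{j-1}a,\dots,va,a,ua,\dots,u^{T-j}a$. So every object of $\cC$ is a quotient of an object of $\cC'$, and $K_1(\cC')\cong K_1(\cC)$ by the resolution theorem.

On $\cC'$, the functor $M\mapsto\bigoplus_jM_j/uM_{j-1}$ is exact and takes values in $\cT_1$. By \eqref{telescope} it induces the same map to $K_1(\cT_T)$ as $e$.
\end{proof}

\begin{theorem}\label{invariance}
The map $K_2(\cP(\Lambda))\to K_2(\cP(R))$ is an isomorphism.
\end{theorem}

\begin{proof}
Setting $t=0$ gives a left inverse, so we prove surjectivity. Setting $z=1$ is an exact functor $\cM^{\gr}(S)\to\cM(R)$. If it kills $M$, then the presentation matrix of $M$ has a small right inverse at $z=1$. Homogenizing it shows that $M\in\cT$. Thus the kernel is $\cT$.

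Homogenizing presentations shows that the functor is essentially surjective. Similarly, a small map between the images of $M$ and $N$ homogenizes to a map $\tau^TM\to N$ with $T$ small, while $z^T:\tau^TM\to M$ is invertible modulo $\cT$. Hence $\cM(R)\simeq\cM^{\gr}(S)/\cT$, and we have an exact sequence
\[
K_2(\cM^{\gr}(S))\to K_2(\cM(R))\to K_1(\cT)\to K_1(\cM^{\gr}(S)).
\]

By Lemma~\ref{graded} and Proposition~\ref{devissage}, the functor $R\otimes_\Lambda-$ maps $K_1(\cP^{\gr}(\Lambda))$ onto $K_1(\cT)$. The sequence $0\to\tau S\to S\to R\to0$ identifies the composite to $K_1(\cM^{\gr}(S))$ with $1-\tau$, which is injective. So the last map above is injective and the first is surjective. By Lemma~\ref{graded} again, the image of the first map comes from $K_2(\cP(\Lambda))$.
\end{proof}

\subsection{Relations as Classes in $K_2$}
An element of $K_2(\cP(R))$ is a word of bounded length in large block matrices. To put a long relation in this form, we perform all of its multiplications at once in separate blocks.

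\begin{proposition}\label{stable}
If $w$ is a short word in $\St_n(R)$ with $\pi(w)=1$, then $w\approx w(0)$.
\end{proposition}

\begin{proof}
Write $w=s_1\cdots s_\ell$. We may assume that no $s_j$ is an inverse letter and that $\ell$ is odd. Let $\mathbf M$ be the endomorphism ring of the object $R^\ell$ of $\cP(R)$. A word $\xi$ over $\mathbf M$ has a short \newterm{expansion} $\bar\xi$ over $R$, given by
\[
x_{pq}(A)\longmapsto\prod_{j,j'}x_{(p,j),(q,j')}(A_{jj'}).
\]
By collecting terms, the expansion of a Steinberg relator is $\approx1$.

For a word $u$ in $\St_n(R)$, let $u^{[j]}$ be its copy on the indices $(p,j)$ with $1\leq p\leq n$. Put $w_j=s_1\cdots s_j$ and
\[
G=\prod_{j=1}^{\ell}w_{j-1}^{[j]},\qquad E=\prod_{j=1}^\ell s_j^{[j]}.
\]
Let $\sigma$ be the even permutation $(p,j)\mapsto(p,j-1)$, with $j$ read modulo $\ell$. Then
\begin{align*}
w^{[\ell]}&\approx\Big(\prod_{j<\ell}w_j^{[j]}\Big)^{-1}GE&&\text{since different copies commute}\\
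&\approx[\tilde\sigma,G^{-1}]\,E&&\text{by Lemma~\ref{calculus}(2).}
\end{align*}

The word $E$ is equivalent to the expansion of $\prod_{p\neq q}x_{pq}(A_{pq})$ for suitable diagonal $A_{pq}\in\mathbf M$. Regard $\sigma$ and $g=\pi(G)$ as elements of $\GL_n(\mathbf M)$. By the Whitehead lemma there are $\alpha,\beta\in\St_{3n}(\mathbf M)$ with matrices $\operatorname{diag}(\sigma,\sigma^{-1},1)$ and $\operatorname{diag}(g^{-1},1,g)$. These are also the matrices of $\tilde\sigma$ and $G^{-1}$, each multiplied by a copy of its inverse on its own new set of indices. So $[\bar\alpha,\bar\beta]\approx[\tilde\sigma,G^{-1}]$ by Lemma~\ref{calculus}(1). We obtain
\[
\xi=[\alpha,\beta]\prod_{p\neq q}x_{pq}(A_{pq})\in K_2(\mathbf M),\qquad\bar\xi\approx w^{[\ell]}.
\]

By Theorem~\ref{invariance}, $\xi$ and $\xi(0)$ have the same image in $K_2(\cP(R))$. This group is the colimit of the groups $K_2(\End(R^\ell\oplus P))$, with $P\in\cP(R)$, along the maps $x_{pq}(A)\mapsto x_{pq}(A\oplus0)$. So there is a finite derivation of $\xi=\xi(0)$ over one of these rings. Expanding it gives $\bar\xi\approx\bar\xi(0)$. Since $\bar\xi(0)\approx w(0)^{[\ell]}$, the proposition follows by renaming indices.
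\end{proof}

\section{Stability with Polynomial Bounds}\label{sec:stability}

The derivation in Proposition~\ref{stable} uses a small but unbounded number of indices. The purpose of this section is to remove them.

\begin{theorem}\label{stability}
If $w$ is a short word in $\St_n(R)$ and $w\approx1$, then $w\approx1$ in $\St_n$.
\end{theorem}

A bounded number of indices can be removed by the classical stability theorems, and we do this first. For the rest, we contract the frames formed by the extra columns of the matrices $g_v$, and use the contraction to break the derivation into pieces of bounded rank.

\subsection{Bounded Rank}
Let $A$ be a commutative ring of stable rank at most $n-2$, and let $r\geq n$. Then $\GL_r(A)=\GL_n(A)E_r(A)$ and $E_r(A)\cap\GL_n(A)=E_n(A)$ \cite{Bas,Vas}. Moreover $K_2(n,A)\to K_2(r,A)$ is an isomorphism \cite{vdK1,ST}. Consequently $\St_n(A)\to\St_r(A)$ is injective with image $\pi^{-1}(\GL_n(A))$. By Corollary~\ref{sr}, all of this applies to $\bR$.

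\begin{proposition}\label{bounded}
Let $r\geq n$ be a constant and let $w$ be a short word in $\St_n(R)$. If $w\approx1$ in $\St_r$, then $w\approx1$ in $\St_n$.
\end{proposition}

\begin{proof}
Take a grid as in Lemma~\ref{grid}. We apply Remark~\ref{transfer} to the families indexed by its vertices, its edges and its squares.

For each vertex there is a word $s_v$ of bounded length with small entries such that $g_v\pi(s_v)\in\GL_n(R)$. On the boundary we take $s_v$ empty. For an edge $e:v\to v'$, the word $s_v^{-1}x_es_{v'}$ then has its matrix in $\GL_n(R)$. So it is transformed in $O(1)$ steps into a word $x'_e$ in $\St_n$. On the boundary we take $x_e'=x_e$.

The new word around each square is trivial in $\St_r(\bR)$, hence in $\St_n(\bR)$. Removing the squares one at a time gives a short derivation of $w$ in $\St_n$.
\end{proof}

\subsection{Contracting Frames}

\begin{definition}
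A \newterm{frame} is an $N\times k$ matrix with a left inverse. The \newterm{standard frame} $E$ has columns $e_1,\dots,e_k$.

Let $A$ assign an $N\times k$ matrix to each point of a box in $\Z^3$. A \newterm{mixture} at a unit cube is a matrix whose $j$th column is, for each $j$, the $j$th column at one of the corners. The \newterm{refinement} $A^\sharp$ is defined on the box dilated by $k$: its $j$th column at $p$ is the $j$th column of
\[
A\Big(\Big\lfloor\frac{p+(j-1)(1,1,1)}{k}\Big\rfloor\Big).
\]
\end{definition}

Adjacent values of $A^\sharp$ differ in at most one column. Each value is a mixture made of at most four blocks of consecutive columns, each block coming from one corner. On a face of the box, $A^\sharp$ depends only on the values of $A$ on that face.

Let $w$ be as in Theorem~\ref{stability}. We number the additional indices in its derivation by $1,\dots,k$, and the indices of $w$ by $k+1,\dots,k+n$. We are free to add coordinates, extending the $g_v$ by the identity.

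\begin{proposition}\label{frames}
There are $N=k+O(1)$, a grid $Q$ for $w$ satisfying (1) and (2) of Lemma~\ref{grid}, and small frames $F_y$ indexed by a box $Q\times[0,H]$ with $H$ small, such that:
\begin{enumerate}
\item on the bottom face, $F_{(v,0)}$ consists of the first $k$ columns of $g_v$;
\item on the other five faces, $F_y=E$;
\item adjacent frames differ in $O(1)$ columns.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from the grid of Lemma~\ref{grid}, and let $M_v$ be the first $k$ columns of $g_v$. A mixture of unitriangular matrices is unitriangular. So by Lemma~\ref{grid}(3), every mixture of the $M_v$ at a unit square is a frame. Near the boundary $M_v=E$.

\smallskip
\emph{Step 1: residue fields.} Fix a maximal ideal $\m$ and work over $R/\m$. For a subspace $U\subset(R/\m)^{k+n}$ put
\[
\Gamma(U)=\{a: e_a\notin U+\langle e_1,\dots,e_{a-1}\rangle\}.
\]
The $e_a$ with $a\in\Gamma(U)$ form a basis modulo $U$. If $U'\subset U$ has codimension $c$, then $\Gamma(U')$ consists of $\Gamma(U)$ and $c$ more elements.

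For $0\leq i\leq k$, let $U$ be the span of the last $k-i$ columns of $M_v$. Define a frame $A(v,i)$ by replacing the first $i$ columns of $M_v$ with $e_{a_1},\dots,e_{a_i}$, where $a_1<\dots<a_i$ are the first $i$ elements of $\Gamma(U)$. Then $A(v,0)=M_v$, and $A(v,i)=E$ if $i=k$ or $M_v=E$. We repeat the bottom and top layers once.

At the corners of a unit cube, the spaces $U$ have a common subspace of bounded codimension. Fix one corner. With $O(1)$ exceptions, every column at another corner is a column at the fixed one, and the two positions differ by $O(1)$. Consider a value of $A^\sharp$ in this cube, and discard these exceptions and the $O(1)$ columns near the ends of its four blocks. What remains are distinct columns of one frame. Hence the values of $A^\sharp$ have kernels of bounded dimension. All of these bounds are absolute constants.

Call a unit cube of the refined box \newterm{bad} if some mixture of $A^\sharp$ at it is not a frame. Cubes touching the boundary are not bad, because of the repeated layers. For each bad cube choose a bounded set of positions outside which its corners agree and have independent columns. At all its corners, replace the columns in those positions by new basis vectors. We use different new vectors for different positions at one vertex, and for vertices which differ modulo $2$. This takes $O(1)$ new coordinates.

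A mixture now consists of distinct new vectors and of independent columns of an old mixture. So we have a labelling $A_\m$ of the refined box for which all mixtures are frames. Its boundary values are the reductions of values over $R$ which do not depend on $\m$: the refinement of $M$ on the bottom, and $E$ elsewhere.

\smallskip
\emph{Step 2: lifting.} Let $c$ be a constant and $T$ a small number, both chosen below. Add coordinates so that there are $N_0\geq k+c$ of them, and then add $Dc$ more. We extend the boundary values to a labelling $B$ over $R$ which reduces to $A_\m$ for every maximal ideal $\m\supset J_T$. We call the columns at interior vertices \newterm{unknown}. In any value of $B^\sharp$, the remaining columns are part of a frame over $R$.

For a matrix $C$, let $\nul_\p C$ be the dimension of its kernel over $k(\p)$. We argue as in the theory of basic elements \cite{EE}. First we choose the top $N_0$ entries of the unknown columns, one column at a time. For each value of $B^\sharp$, let $C$ consist of the top $N_0$ rows of its columns determined so far. We maintain the condition
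\begin{equation}\label{basic}
\nul_\p C+\dim R/\p\leq D\qquad\text{for all $T$-large }\p .
\end{equation}
It holds at the start, when $\nul_\p C=0$. A prime at which equality holds is minimal over an ideal of minors of $C$, or is zero. Indeed, a smaller prime is again $T$-large, so it has smaller nullity. Adding a column raises each nullity by at most one. So \eqref{basic} is preserved if the new column avoids the column span of $C$ at each prime where equality holds. That span has codimension at least $c$.

Next we choose the remaining rows in $D$ rounds of $c$ rows, for all unknown columns at once. Suppose that $\nul_\p C+\dim R/\p\leq b$ for all $T$-large $\p$ with $\nul_\p C>0$, where $C$ now includes the rows chosen so far. Initially $b=D$. The primes at which equality holds are again minimal over ideals of minors. At each of them pick a nonzero kernel vector. It involves an unknown column, so the choices of $c$ new rows which annihilate it form a subspace of codimension $c$. Avoiding these subspaces lowers $b$ by one. After $D$ rounds, every value of $B^\sharp$ has rank $k$ at every $T$-large prime.

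We make each choice by Lemma~\ref{avoid}, with the prescribed residues modulo $J_T$. To see that it applies, take $T$ at least as large as $N$, the number of values of $B^\sharp$, and the sizes of the entries of the $M_v$. Then all entries have size at most $T^\kappa$ throughout. By Lemma~\ref{count}, each choice must avoid at most $T^{\kappa'}$ subspaces, where $\kappa'$ depends only on $R$. So any constant $c>\kappa'$ will do.

At the other primes, the values of $B^\sharp$ have rank $k$ by Step 1. Hence they are small frames.

\smallskip
\emph{Step 3: the bottom face.} We have refined twice. Dilate the original grid by $k^2$, and label the point $p$ by $g_{\lfloor p/k^2\rfloor}$, with the old labels or empty words on the edges. This gives the grid $Q$. The frame $M_{\lfloor p/k^2\rfloor}$ differs from the bottom value of $B^\sharp$ at $p$ in at most two columns. We attach these frames to $B^\sharp$ as a new bottom layer.
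\end{proof}

\subsection{Summing over the Contraction}
We call a short word \newterm{narrow} if it has $O(1)$ different column indices.

\begin{lemma}\label{labels}
After adding $O(1)$ indices, the edges of $Q\times[0,H]$ can be labelled by narrow words such that:
\begin{enumerate}
\item the word around every unit square has trivial matrix;
\item the bottom face carries the labels $x_e$;
\item on the four sides, vertical edges carry the empty word, and horizontal edges carry the label $x_e$ below them;
\item on the top face, all column indices lie in one bounded set $Z_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an edge $e:y\to y'$ whose frames differ in the columns $f_j,f'_j$ with $j\in Z$. Add $O(1)$ coordinates on which all frames vanish. Among these choose distinct basis vectors $b_j$ for $j\in Z$, with coordinate functionals $b_j^*$. By Proposition~\ref{linear}, the two frames have small left inverses vanishing on the new basis vectors. Let $\phi_j,\phi_j'$ be their $j$th rows. Then
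\[
X_e=\Big(1-\sum_{j\in Z}b_j\phi'_j\Big)\Big(1+\sum_{j\in Z}(f'_j-f_j)b_j^*\Big)\Big(1+\sum_{j\in Z}b_j\phi_j\Big)
\]
satisfies $X_eF_y=F_{y'}$. It is a product of $O(1)$ small matrices $1+u\phi$, where $\phi u=0$ and $\phi$ vanishes on the common columns of the two frames. If the frames are equal, then $X_e=1$.

Extend the $g_v$ from the bottom face by putting $g_{y'}=X_eg_y$ along upward edges. These matrices and their inverses are small, since each $X_e$ was computed from two frames alone. The first $k$ columns of $g_y$ are $F_y$. We must represent each $g_y^{-1}g_{y'}$ by a narrow word. We use two observations.

(a) If $y$ is a corner of a square containing $e$, then $g_y^{-1}X_eg_y$ is the matrix of a narrow word. Indeed, its factors are $1+u\phi$ with $\phi u=0$, where now $\phi$ has $O(1)$ nonzero entries. With a new index $0$ we have $1+u\phi=[1+ue_0^*,\,1+e_0\phi]$.

(b) Suppose that $h$ fixes $E$ and is the matrix of a narrow word with indices in $\{0,\dots,N\}$. Then it is the matrix of a short word with column indices in a fixed bounded set $Z_0$. Namely, let $Z_1=\{0,k+1,\dots,N\}$, and let $Z_2\subset\{1,\dots,k\}$ be the set of remaining column indices. Truncate the word to $Z_1\cup Z_2$. Multiply it by letters $x_{ij}$ with $i\in Z_2$ and $j\in Z_1$, so that its matrix is the identity outside the block on $Z_1$. Rename $Z_2$ using a fixed bounded set of new indices, which does not change this matrix. Finally, restore $h$ by letters $x_{ij}$ with $1\leq i\leq k$ and $j\in Z_1$.

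Vertical edges are covered by (a). For a horizontal edge $e:y\to y'$ put $h_e=g_{y'}^{-1}X_eg_y$, which fixes $E$. On the bottom face it is the matrix of a narrow word, by (a). Let $e^+$ be the edge above $e$, and let $V,V'$ be the matrices $X$ of the upward edges at $y,y'$. Then
\[
h_{e^+}=h_e\cdot g_y^{-1}\big(X_e^{-1}V'^{-1}X_{e^+}V\big)g_y .
\]
The second factor fixes $E$, and (a) and (b) apply to it with uniform bounds. As $H$ is small, every $h_e$ is the matrix of a short word with column indices in $Z_0$. Hence $g_y^{-1}g_{y'}=(g_y^{-1}X_eg_y)h_e^{-1}$ is the matrix of a narrow word.

On the top and the sides we have $X_e=1$. This gives (4), and shows that the labels prescribed in (3) have the correct matrices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stability}]
Take the labelling of Lemma~\ref{labels}, and let $r$ be a sufficiently large constant. Let $\alpha$ be a short word with $\pi(\alpha)=1$ whose column indices lie in a set $Z$ with $|Z|\leq r$. Let $\langle\alpha\rangle$ be the truncation $\alpha_Z$, with its indices renamed by an injection $Z\to\{1,\dots,r\}$. In the rest of the proof, $\approx$ means equivalence in $\St_{r+3}$.

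By Lemma~\ref{calculus}(3), enlarging $Z$ does not change $\langle\alpha\rangle$ up to $\approx$. Two injections differ by an even permutation of $\{1,\dots,r+2\}$. So by parts (1) and (2) of that lemma, the injection does not matter either. Part (1) also shows that the words $\langle\alpha\rangle$ commute with each other up to $\approx$, and that
\[
\langle\alpha\beta\rangle\approx\langle\alpha\rangle\langle\beta\rangle,\qquad\langle\gamma\alpha\gamma^{-1}\rangle\approx\langle\alpha\rangle,
\]
whenever the short words in each formula have at most $r$ column indices in total.

For an oriented unit square $s$, write $\langle s\rangle$ for the word obtained in this way from its boundary. The boundary words of the six faces of a unit cube, conjugated by paths in the cube, have a freely trivial product. The twelve edges have $O(1)$ column indices in total. So the product of the six words $\langle s\rangle$ is $\approx1$.

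Multiply these relations over all cubes, whose number is small. Each interior square occurs twice with opposite orientations, and cancels after a small number of commutations. We conclude that $\prod\langle s\rangle\approx1$, where $s$ runs over the boundary of the box.

On the bottom face $\langle s\rangle\approx1$, by Lemma~\ref{grid}(1) with $Z$ containing all indices involved. On the sides the boundary words are freely trivial. Hence the product over the top face is $\approx1$. The boundary of the top face reads $w$, and all its labels have column indices in $Z_0$. So $w$ is freely equal to a product of conjugates of the words around its squares, by short words with column indices in $Z_0$. Therefore
\[
w\approx\langle w\rangle\approx\prod_{s\text{ in the top face}}\langle s\rangle\approx1
\]
in $\St_{r+3}$, where the indices of $w$ are again called $1,\dots,n$. Proposition~\ref{bounded} completes the proof.
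\end{proof}

\section{Dehn Functions and Embeddings}\label{sec:main}

We now combine the previous three sections. They reduce a relation over $R$ to a relation over $\Lambda$, where the group is arithmetic.

\subsection{The Isoperimetric Inequality}
The following lemma is due to Young \cite{You} for $m=1$. It is contained in \cite{BEW} when $m$ has at least two prime factors. We deduce it from Young's theorem for all $m$.

\begin{lemma}\label{base}
For $n\geq5$, the Dehn function of $\Gamma=\SL_n(\Z[1/m])$ is bounded by a polynomial.
\end{lemma}

\begin{proof}
The group $\Gamma$ is finitely presented \cite{BS}. It acts cocompactly on the product of the Bruhat--Tits buildings at the primes dividing $m$. This is a locally finite CAT(0) complex, and it has a vertex $o$ with stabilizer $\Gamma_0=\SL_n(\Z)$.

Given a loop $\gamma_0,\dots,\gamma_\ell$ based at $1$, join $o$ to the points $\gamma_jo$ by geodesics. By convexity of the metric we obtain a grid of $O(\ell^2)$ elements $\gamma_v$, bounded by the loop, such that adjacent points $\gamma_vo$ are at bounded distance. All of these points are within $O(\ell)$ of $o$. Replacing each interior $\gamma_v$ by the Hermite normal form in $\gamma_v\Gamma_0$, we may assume that all entries have size $O(\ell)$.

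For adjacent vertices, $\gamma_v^{-1}\gamma_{v'}=fh$, where $f$ lies in a fixed finite set and $h\in\Gamma_0$ has entries of size $O(\ell)$. By \cite{LMR}, $h$ has word length $O(\ell)$ in $\Gamma_0$. So each square gives a loop of length $O(\ell)$ whose vertices move $o$ a bounded distance. Such a loop lies in a bounded neighborhood of $\Gamma_0$, and is pushed into $\Gamma_0$ by $O(\ell)$ relations. There it has area $O(\ell^2)$ \cite{You}. The total area is $O(\ell^4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
By Suslin's theorem $\SL_n(R)$ is generated by elementary matrices \cite{Sus1}, and hence by $\Sigma$. To our finite presentation of $\St_n(R)$ we add a finite presentation of $\SL_n(\Lambda)$, on the letters of $\Sigma$ whose entries are not among the $t_i$.

Let $I$ be the set of all words $w$ in $\Sigma$ with $\pi(w)=1$, and put $L(w)=|w|+2$. Then $w$ itself is a short word. By Proposition~\ref{stable} and Theorem~\ref{stability}, we have $w\,w(0)^{-1}\approx1$ in $\St_n$. Here we may take $w(0)$ to be $w$ with the letters $x_{ij}(t_a)^{\pm1}$ deleted. By Proposition~\ref{area}, the area of $w\,w(0)^{-1}$ is at most $(|w|+2)^C$, with $C$ independent of $w$.

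Finally, $w(0)$ is a relation of length at most $|w|$ in $\SL_n(\Lambda)$. This group is finite or is covered by Lemma~\ref{base}. So our finitely many relators present $\SL_n(R)$, and every relation has polynomial area.
\end{proof}

\subsection{Embedding Linear Groups}

\begin{proof}[Proof of Theorem~\ref{main2}]
A finitely generated subgroup of $\GL_r(K)$ lies in $\GL_r(A)$ for a finitely generated subring $A\subset K$. Let $K_0$ be the prime field. After inverting one element of $A$, we may assume that $A\otimes K_0$ is regular. By Noether normalization it is finite over a polynomial ring $K_0[t_1,\dots,t_d]$, and it is projective over this ring because it is Cohen--Macaulay.

In characteristic zero, this spreads out after inverting an integer $m$. So in all cases we may assume that $A$ is a finitely generated projective module over a subring $R=\Lambda[t_1,\dots,t_d]$ of $K$, with $\Lambda=\F_p$ or $\Z[1/m]$. Choose an $R$-module $P$ with $A^r\oplus P\cong R^N$. Then
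\[
\GL_r(A)\hookrightarrow\GL_N(R)\hookrightarrow\SL_n(R)\subset\SL_n(K)
\]
for every $n>N$. For large $n$, the group $\SL_n(R)$ is finitely presented with polynomial Dehn function. This is Theorem~\ref{main1} if $d\geq1$. If $d=0$, the group is finite or is covered by Lemma~\ref{base}.
\end{proof}

\end{document}
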